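\documentclass[a4paper]{amsart}

\usepackage{amssymb, amsthm, amsmath, esint}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\St}{\mathbb{S}^2}
\newcommand{\m}{\boldsymbol{m}}
\newcommand{\ez}{\mathbf{e}_3}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BMO}{\mathrm{BMO}}
\renewcommand{\div}{\mathop{\mathrm{div}}\nolimits}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{definition}{Definition}
\newtheorem*{notation}{Notation}

\title[Landau-Lifshitz-Gilbert in all dimensions]{Global solvability in BMO and regularity for the Landau-Lifshitz-Gilbert equation in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Landau-Lifshitz-Gilbert equation on $\R^n$ is globally well-posed for all initial maps of small mean oscillation, as conjectured by Lin, Lai and Wang. For $n\ge3$ this is sharp on the Besov scale: smallness in $\dot B^0_{\infty,q}$ prevents blow-up if and only if $q\le2$. For large data we show that weak solutions with gradient bounded in $L^n$ are smooth, which answers a question of Melcher, and that partially regular global solutions exist in every dimension $n\ge3$. The proofs rest on a small energy regularity theorem that holds without the restriction $n\le4$.
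\end{abstract}

\maketitle

\section*{Introduction and results}

The damped precession of a magnetization $\m:(0,T)\times\R^n\to\St$ is described by the Landau-Lifshitz-Gilbert equation (LLG)
\begin{equation}\label{eq:LLG}
\del_t\m=-\m\times\Delta\m-\lambda\,\m\times(\m\times\Delta\m),\qquad\lambda>0 .
\end{equation}
This quasilinear parabolic system dissipates the energy
$$E(\m)=\frac12\int_{\R^n}|\nabla\m|^2\,dx,$$
which is supercritical for $n\ge3$. Unlike the harmonic map heat flow, it has no known Bochner inequality or parabolic monotonicity formula.

Melcher \cite{M12} proved for $n\ge3$ that \eqref{eq:LLG} has a unique global smooth solution if $\m_0-\m_\infty\in H^1\cap W^{1,n}$ for some $\m_\infty\in\St$ and $\|\nabla\m_0\|_{L^n}$ is small. Lin, Lai and Wang \cite{LLW} replaced $L^n$ by the Morrey space $M^{2,2}$. They conjectured that it is enough for the seminorm
$$[\m_0]_{\BMO}=\sup_{\text{cubes }Q}\fint_Q\Big|\m_0-\fint_Q\m_0\Big|\,dx$$
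to be small, as is the case for the heat flow \cite{W11}. The closest result is due to Guti\'errez and de Laire \cite{GL}, who use the stereographic projection. They assume that $\m_0$ keeps a distance $d>0$ from some point of $\St$, and that $[\m_0]_{\BMO}$ lies below a threshold which tends to zero with $d$. Our first result proves the conjecture.

\begin{theorem}\label{thm:BMO}
Let $\lambda>0$ and $n\ge2$. There are constants $\rho,\eta,c>0$ with $c\rho<\eta$ such that the following holds. For every measurable $\m_0:\R^n\to\St$ with
$$[\m_0]_{\BMO}\le\rho$$
there is a smooth solution $\m:(0,\infty)\times\R^n\to\St$ of \eqref{eq:LLG} such that $\m(t)\to\m_0$ in $L^2_{\rm loc}$ as $t\searrow0$ and
\begin{equation}\label{eq:main}
\sup_{t>0}\sqrt t\,\|\nabla\m(t)\|_{L^\infty}+\sup_{t>0}\,[\m(t)]_{\BMO}\le c\,[\m_0]_{\BMO}.
\end{equation}
It is the only smooth solution with these initial values that satisfies
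\begin{equation}\label{eq:class}
\nabla\m\in L^\infty_{\rm loc}\big((0,\infty);L^\infty(\R^n)\big)\quad\text{and}\quad\liminf_{t\searrow0}\,[\m(t)]_{\BMO}<\eta .
\end{equation}
For $3\le p\le\infty$ and $t>0$, any two such solutions $\m$, $\tilde\m$ satisfy
$$\|\m(t)-\tilde\m(t)\|_{L^p}\le c\,\|\m_0-\tilde\m_0\|_{L^p}\quad\text{and}\quad\|\nabla\m(t)\|_{L^p}\le c\,\|\nabla\m_0\|_{L^p}.$$
If $\m_0-\m_\infty\in H^1$, then $E(\m(t))\le E(\m_0)$, and $\m(t)\to\m_\infty$ in $C^1(\R^n)$ as $t\to\infty$.
\end{theorem}

By Poincar\'e's inequality the data of \cite{M12,LLW} have small mean oscillation. So does $\m_0(x)=\Gamma(\eps\log|x_1|)$, where $\eps$ is small and $\Gamma:\R\to\St$ is a unit speed curve with dense image. This map is not in $H^1_{\rm loc}$ and omits no open set, so none of the earlier results applies to it.

Let $\dot\Delta_\ell$ be the Littlewood-Paley projections, and let $\|f\|_{\dot B^0_{\infty,q}}$ be the $\ell^q(\Z)$ norm of the sequence $\|\dot\Delta_\ell f\|_{L^\infty}$. Since $\dot B^0_{\infty,2}\hookrightarrow\BMO$, Theorem \ref{thm:BMO} covers small data in $\dot B^0_{\infty,q}$ for $q\le2$. This range is optimal.

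\begin{theorem}\label{thm:sharp}
Let $\lambda>0$, $n\ge3$, $2<q\le\infty$ and $\eps>0$. There is a smooth map $\m_0:\R^n\to\St$, equal to $\ez$ outside a compact set and with $\|\m_0-\ez\|_{\dot B^0_{\infty,q}}<\eps$, whose classical solution blows up in finite time.
\end{theorem}

We turn to large data. Melcher \cite{M12} asked whether an arbitrary weak solution is regular if its gradient is merely bounded in $L^n$. For the heat flow see Wang \cite{W08}, whose proof uses tools that LLG lacks. The answer is affirmative, and for smooth solutions a bound along one sequence of times suffices. The notions of solution are fixed in Section \ref{sec:local}.

\begin{theorem}\label{thm:Ln}
Let $\lambda>0$, $n\ge3$, $T<\infty$, and let $\m$ be a weak solution of finite energy in $(0,T)\times\R^n$.
\begin{enumerate}
\item[(a)] If $\nabla\m\in L^\infty((0,T);L^n(\R^n))$, then $\m$ is smooth in $(0,T]\times\R^n$.
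\item[(b)] If $\m$ is smooth in $(0,T)\times\R^n$ and $\liminf_{t\nearrow T}\|\nabla\m(t)\|_{L^n}<\infty$, then every derivative of $\m$ stays uniformly bounded as $t\nearrow T$.
\end{enumerate}
In particular, $\|\nabla\m(t)\|_{L^n}\to\infty$ at a finite blow-up time.
\end{theorem}

Without a critical bound one can only expect partial regularity, as proved for the heat flow by Chen and Struwe \cite{CS}. For LLG this is due to Moser \cite{Mo}, Melcher \cite{M05} and Wang \cite{W06} when $n\le4$; see also \cite{Liu} for solutions subject to a stationarity condition. The arguments of \cite{Mo,M05,W06} break down for $n\ge5$, and to our knowledge the following result was open in that range.

\begin{theorem}\label{thm:partial}
Let $\lambda>0$, $n\ge3$, and let $\m_0:\R^n\to\St$ have finite energy $E_0$. Then \eqref{eq:LLG} has a global weak solution of finite energy with $\m(0)=\m_0$ and $E(\m(t))\le E_0$, which is smooth outside a relatively closed set $\Sigma\subset(0,\infty)\times\R^n$. The set $\Sigma$ has finite $n$-dimensional parabolic Hausdorff measure, and its time slices satisfy, with $c=c(\lambda,n)$,
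$$\mathcal H^{n-2}(\Sigma_t)\le c\,E_0\quad\text{for all }t>0,\qquad\Sigma_t=\emptyset\quad\text{for }t>c\,E_0^{2/(n-2)}.$$
\end{theorem}

Our constants are not uniform as $\lambda\searrow0$, and the proofs use that the target is a sphere.

All four theorems depend on Proposition \ref{prop:eps}, which says that small scaled energy in a single parabolic cylinder implies regularity. After the preliminaries of Section \ref{sec:local} we prove it in Section \ref{sec:eps}. As in \cite{Mo,M05,W06}, we regard a time slice as an approximate harmonic map with tension field in $L^2$. For $n\ge5$ this is too weak to give a monotonicity formula at every point. We use monotonicity only at those points where the energy dominates the tension on all scales, and a covering argument shows that the remaining points carry little energy. This dichotomy is borrowed from the theory of varifolds, in particular from Brakke's clearing-out lemma \cite{Br}. At the good points we exploit the divergence structure of the nonlinearity in the spirit of \cite{Ev,Ch,CWY}, together with Hedberg's interpolation \cite{He}.

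Section \ref{sec:BMO} contains the estimates for Theorem \ref{thm:BMO}. We use the Carleson norm of Koch and Tataru \cite{KT} and compare $\m$ with the caloric extension of $\m_0$, as in \cite{KL,W11}. The precession term is not a small perturbation, but its leading part drops out of a weighted energy estimate. In Section \ref{sec:BU} we prove backward uniqueness in exterior domains for $\del_t-(\lambda-i)\Delta$. We combine the Appell transform with convex weights as in \cite{EKPV}, using Meshkov's exponent $4/3$ \cite{Me}.

The theorems are proved in Section \ref{sec:proofs}. Theorem \ref{thm:Ln} follows the blow-up scheme developed for the Navier-Stokes equations in \cite{ESS,Se}. Theorem \ref{thm:sharp} combines the topological argument of Chen and Ding \cite{CD}, applied to LLG for $n=3,4$ in \cite{DW07}, with lacunary oscillations like those in \cite{BP,Yo}.

\section{Local energy and interior regularity}\label{sec:local}

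\begin{notation}
Throughout, $n\ge2$, and $c$ denotes constants that depend only on $\lambda$ and $n$. For $z=(t,x)$ we set $P_r(z)=(t-r^2,t)\times B_r(x)$, and we omit the centre if it is the origin. We use the weights $\omega_{x,r}(y)=\exp(-|y-x|/r)$ and $\omega=\omega_{0,1}$. The Hardy-Littlewood maximal operator is $\M$. We fix a radial mollifier $\varphi$ supported in $B_1$ and write $\varphi_s=s^{-n}\varphi(\cdot/s)$.
\end{notation}

\subsection{Classical, weak and strong solutions}
We use the following local theory, see \cite[Proposition 1]{M12} and \cite{DW01,Ta}. If $\m_0-\m_\infty\in H^\infty=\bigcap_kH^k$, there is a unique maximal solution with $\m-\m_\infty\in C^0([0,T_*);H^\infty)$. Its energy is nonincreasing, and $T_*$ is finite only if $\nabla\m$ is unbounded. The same holds on the torus for smooth periodic data. We call these solutions \emph{classical}.

A \emph{weak solution} is an $\St$-valued map with $\nabla\m,\del_t\m\in L^2_{\rm loc}$ such that
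\begin{equation}\label{eq:div}
\del_t\m=\div(\lambda\nabla\m-\m\times\nabla\m)+\lambda|\nabla\m|^2\m
\end{equation}
in the sense of distributions. It has \emph{finite energy} if $\nabla\m\in L^\infty_tL^2_x$ and $\del_t\m\in L^2_tL^2_x$.

We treat LLG and its Ginzburg-Landau approximation together. For a parameter $\kappa>0$ and an $\R^3$-valued map $u$ with $|u|\le1$ we set
$$g=1-|u|^2,\qquad e_\kappa=|\nabla u|^2+\frac{g^2}{2\kappa^2},\qquad\tau=\Delta u+\frac{g}{\kappa^2}\,u .$$
For $\kappa=0$ we require $|u|=1$ and set $g=0$, $e_0=|\nabla u|^2$ and $\tau=\Delta u+|\nabla u|^2u$. In either case we call $u$ \emph{admissible}, and we have
\begin{equation}\label{eq:Omega}
\div(u\times\nabla u)=u\times\tau .
\end{equation}

\begin{definition}
A strong solution with parameter $\kappa\ge0$ is an admissible map with $\del_tu,\nabla u,\nabla^2u\in L^2_{\rm loc}$ such that
\begin{equation}\label{eq:Gilbert}
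\lambda\,\del_tu+u\times\del_tu=(1+\lambda^2)\,\tau .
\end{equation}
Its scaled energy is $\displaystyle\E_u(z,r)=r^{-n}\int_{P_r(z)}e_\kappa$.
\end{definition}

Parabolic rescaling of $P_r$ to $P_1$ replaces $\kappa$ by $\kappa/r$ and preserves $\E$. For $\kappa=0$ the distributional forms of \eqref{eq:div} and \eqref{eq:Gilbert} are equivalent, as one sees from test functions of the form $\m\times\Phi$.

\subsection{The local energy inequality}

\begin{lemma}\label{lem:energy}
A strong solution in $P_r(z_0)$, where $z_0=(t_0,x_0)$, satisfies
\begin{equation}\label{eq:local}
\sup_{t_0-r^2/4<t<t_0}\int_{B_{r/2}(x_0)}e_\kappa(t)+\int_{P_{r/2}(z_0)}\big(|\del_tu|^2+|\tau|^2\big)\le c\,r^{n-2}\E_u(z_0,r).
\end{equation}
A strong solution $\m$ with $\kappa=0$ and finite energy in $(0,T)\times\R^n$ satisfies, for $s>0$ and $s+r^2\le T$,
\begin{equation}\label{eq:forward}
\sup_{s<t<s+r^2}\int|\nabla\m(t)|^2\omega_{x,r}+\int_s^{s+r^2}\!\!\int|\del_t\m|^2\omega_{x,r}\le c\int|\nabla\m(s)|^2\omega_{x,r}.
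\end{equation}
\end{lemma}

\begin{proof}
The regularity of $u$ implies that $\nabla u$ is continuous in time with values in $L^2_{\rm loc}$. For a compactly supported Lipschitz function $\zeta(x)$ it also justifies
$$\frac{d}{dt}\int e_\kappa\zeta^2=-2\int\del_tu\cdot\tau\,\zeta^2-4\int\zeta\,\del_tu\cdot(\nabla\zeta\cdot\nabla)u .$$
By \eqref{eq:Gilbert} we have $|\tau|\le c|\del_tu|$ and
$$\frac{d}{dt}\int e_\kappa\zeta^2+\frac{\lambda}{1+\lambda^2}\int|\del_tu|^2\zeta^2\le c\int e_\kappa|\nabla\zeta|^2 .$$
A cut-off in time gives \eqref{eq:local}. For \eqref{eq:forward} we let $\zeta^2$ approximate $\omega_{x,r}$ and apply Gronwall's lemma.
\end{proof}

\subsection{From energy decay to smoothness}
The next lemma is of a standard type, compare \cite{GS}.

\begin{lemma}\label{lem:Morrey}
Let $0<\eps\le1$, and let $\m$ be a weak solution in $P_1$ with
$$\int_{P_r(z)}\big(|\nabla\m|^2+r^2|\del_t\m|^2\big)\le\eps^2r^{n+3/2}\quad\text{for all }z\in P_{3/4},\ r\le\tfrac18 .$$
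Then $\m$ is smooth in $P_{1/2}$, and $|\del_t^l\nabla^j\m|\le c_{j,l}\,\eps$ there for $j+l\ge1$.
\end{lemma}

\begin{proof}
H\"older norms refer to the parabolic distance $d$. By Poincar\'e's inequality and Campanato's criterion, $\m$ is $\frac34$-H\"older continuous in $P_{3/4}$ with seminorm at most $c\eps$. Fix $z\in P_{5/8}$ and $r\le\frac1{32}$, and let $p=\m(z)$. Then
$$\del_t\m-(\lambda-p\,\times)\Delta\m=\lambda|\nabla\m|^2\m+\div\big((p-\m)\times\nabla\m\big).$$
The matrix $\lambda-p\,\times$ is normal with eigenvalues $\lambda$ and $\lambda\pm i$. Hence the operator on the left has a Gaussian fundamental solution, whose gradient is bounded by $c\,d^{-n-1}$.

Let $v_1$ and $v_2$ be the potentials of the two terms on the right, with $\nabla\m$ replaced by zero outside $P_r(z)$. Summation over dyadic cylinders gives $|\nabla v_1|\le c\eps^2r^{1/2}$ in $P_r(z)$, and the energy estimate gives $\fint_{P_r(z)}|\nabla v_2|^2\le c\eps^4r$. The map $\m-v_1-v_2$ solves the homogeneous system in $P_r(z)$. Therefore the mean square oscillation $\Psi(r)$ of $\nabla\m$ over $P_r(z)$ satisfies
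$$\Psi(\theta r)\le c\,\theta^2\Psi(r)+c\,\theta^{-n-2}\eps^4r\quad\text{for }0<\theta<1 .$$
Iteration yields $\Psi(r)\le c\eps^2r$, so the $\frac12$-H\"older norm of $\nabla\m$ in $P_{5/8}$ is at most $c\eps$. The claim now follows by repeated use of the interior Schauder estimates for linear strongly parabolic systems \cite{Sch}.
\end{proof}

\section{Small energy regularity in all dimensions}\label{sec:eps}

\subsection{Estimates on time slices}
Let $u=u(x)$ be admissible and of class $H^2_{\rm loc}$. The tensor $T_{ij}=e_\kappa\delta_{ij}-2\,\del_iu\cdot\del_ju$ belongs to $W^{1,1}_{\rm loc}$ and satisfies $\sum_i\del_iT_{ij}=-2\,\tau\cdot\del_ju$. Its trace is at least $(n-2)e_\kappa$, and its eigenvalues are at most $e_\kappa$. Integrating against the radial vector field we obtain, for $\mu(s)=\int_{B_s(x)}e_\kappa$ and almost every $s$,
\begin{equation}\label{eq:Pohozaev}
(n-2)\,\mu(s)\le s\,\mu'(s)+2s\int_{B_s(x)}|\tau||\nabla u| .
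\end{equation}
The following reverse Poincar\'e inequality is the main new estimate.

\begin{proposition}\label{prop:slice}
Let $0<\delta\le1$ and $0\le\kappa\le\delta r$. If $u\in H^2(B_{3r})$ is admissible and $r^{2-n}\int_{B_{3r}}e_\kappa\le\delta^2$, then for every $p\in\R^3$
$$\int_{B_r}e_\kappa\le c\int_{B_{3r}}\Big(\frac{|u-p|^2}{r^2}+\delta\,e_\kappa+r^2|\tau|^2\Big).$$
\end{proposition}

\begin{proof}
We may assume $r=1$, and we set $\Xi=\int_{B_3}(\delta e_\kappa+|\tau|^2)$. Since $\varphi$ is radial, there is $\psi\in C_0^\infty(B_1)$ with $\nabla\psi(y)=-y\,\varphi(y)$. With $\psi_s=s^{-n}\psi(\cdot/s)$ we have
\begin{equation}\label{eq:mollifier}
\del_s\varphi_s=s\,\Delta\psi_s .
\end{equation}

\emph{Step 1: Good and bad points.} Let $G$ be the set of $x\in B_2$ such that
$$\int_{B_s(x)}|\tau|^2\le\int_{B_s(x)}e_\kappa\quad\text{for all }0<s\le1 .$$
Every point of $B_2\setminus G$ is the centre of a ball in $B_3$ on which the opposite inequality holds. By Besicovitch's covering theorem,
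\begin{equation}\label{eq:bad}
\int_{B_2\setminus G}e_\kappa\le c\int_{B_3}|\tau|^2 .
\end{equation}
For $x\in G$ the last term in \eqref{eq:Pohozaev} is at most $2s\mu(s)$. So $\exp(2s)\,s^{2-n}\mu(s)$ is nondecreasing, and
\begin{equation}\label{eq:good}
\fint_{B_s(x)}\big(e_\kappa+|\tau|^2\big)\le\frac{c\,\delta^2}{s^2}\quad\text{for }x\in G,\ 0<s\le1 .
\end{equation}

\emph{Step 2: The modulus.} This step is needed only for $\kappa>0$. Let $x\in G$ be a Lebesgue point of $u$. We have $|\Delta u|\le|\tau|+\kappa^{-1}\sqrt{2e_\kappa}$, so \eqref{eq:mollifier} and \eqref{eq:good} give
$$|u(x)-\varphi_\kappa*u(x)|\le c\int_0^\kappa s\fint_{B_s(x)}|\Delta u|\,ds\le c\,\delta .$$
By Poincar\'e's inequality and \eqref{eq:good} with $s=\kappa$, it follows that the averages of $|u-u(x)|$ and of $g$ over $B_\kappa(x)$ are at most $c\delta$. Hence $g(x)\le c\delta$. Together with \eqref{eq:bad} this shows $\int_{B_2}g\,e_\kappa\le c\,\Xi$. Next,
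$$-\tfrac12\Delta g+\kappa^{-2}g=|\nabla u|^2+\kappa^{-2}g^2+u\cdot\tau\le2e_\kappa+|\tau| .$$
We test with $g\zeta^2$ for a cut-off function $\zeta$ and use $g^2\le2\kappa^2e_\kappa\le2\delta e_\kappa$. The result is
\begin{equation}\label{eq:modulus}
\int_{B_{3/2}}\Big(|\nabla g|^2+\frac{g^2}{\kappa^2}+g^2|\nabla u|^2\Big)\le c\int_{B_2}\big(g\,e_\kappa+g^2+|\tau|^2\big)\le c\,\Xi .
\end{equation}

\emph{Step 3: The gradient at good points.} Set $\Omega_j=u\times\del_ju$ and $F_j=g\,\del_ju-\frac12(\del_jg)\,u$, so that $\del_ju=F_j-u\times\Omega_j$. Let $w\in H^1_0(B_{3/2})$ solve $\Delta w=\div F$. Then $\|\nabla w\|_{L^2}^2\le c\,\Xi$ by \eqref{eq:modulus}, and $w=0$ if $\kappa=0$. By \eqref{eq:Omega}, the map $v=u-w$ satisfies
$$\Delta v=-\sum_j\del_j\big((u-\bar u)\times\Omega_j\big)-\bar u\times(u\times\tau)$$
for every constant vector $\bar u$.

Let $x\in G\cap B_1$ and $s\le\frac12$, and let $\bar u$ be the mean of $u$ over $B_s(x)$. The exponent $q=\frac{2n}{n+1}<2$ is conjugate to its own Sobolev exponent. Thus \eqref{eq:mollifier} and the Sobolev-Poincar\'e inequality give
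\begin{align*}
|\del_s(\varphi_s*\nabla v)(x)|&\le\frac cs\fint_{B_s(x)}|u-\bar u||\nabla u|+c\fint_{B_s(x)}|\tau|\\
&\le c\Big(\fint_{B_s(x)}|\nabla u|^q\Big)^{2/q}+c\fint_{B_s(x)}|\tau| .
\end{align*}
Extend $\nabla u$ and $\tau$ by zero outside $B_3$, and put $H=(\M|\nabla u|^q)^{1/q}$. By \eqref{eq:good}, the first term on the right is at most $c\min\{H(x)^2,\delta^2s^{-2}\}$. The integral of this minimum over $0<s<\infty$ equals $2\delta H(x)$. Hence, for almost every $x\in G\cap B_1$,
$$|\nabla v(x)|\le|\varphi_{1/2}*\nabla v(x)|+c\,\delta H(x)+c\,\M\tau(x).$$
The first term on the right is at most $c\|u-p\|_{L^2(B_3)}+c\|\nabla w\|_{L^2}$. Since $\M$ is bounded on $L^{2/q}$ and on $L^2$, we conclude that
$$\int_{G\cap B_1}|\nabla u|^2\le c\int_{B_3}|u-p|^2+c\,\Xi .$$
Adding \eqref{eq:bad} and \eqref{eq:modulus} completes the proof.
\end{proof}

\subsection{Energy decay}

\begin{lemma}\label{lem:decay}
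There are $\theta\in(0,\frac1{16})$ and $\eps_1>0$, depending only on $\lambda$ and $n$, such that every strong solution in $P_1$ with $\kappa\le\eps_1$ and $\E_u(0,1)\le\eps_1^2$ satisfies
$$\E_u(0,\theta)\le\theta^{3/2}\,\E_u(0,1).$$
\end{lemma}

\begin{proof}
Fix $\theta<\frac1{16}$ and suppose that no $\eps_1$ works. Then there are strong solutions $u_k$ with $\kappa_k\to0$ and $0<\eps_k^2=\E_{u_k}(0,1)\to0$ such that $\E_{u_k}(0,\theta)>\theta^{3/2}\eps_k^2$. Let $p_k$ be the mean of $u_k$ over $P_{1/2}$. By \eqref{eq:local}, the maps $v_k=(u_k-p_k)/\eps_k$ are bounded in the space-time Sobolev space $H^1(P_{1/2})$. Along a subsequence $p_k\to p$, and $v_k\to v$ weakly in $H^1$ and strongly in $L^2$.

We have $\|g_k/\eps_k\|_{L^2}\le\sqrt2\,\kappa_k\to0$, so $|p|=1$. If $D$ denotes the space-time gradient, then $2u_k\cdot Dv_k=-D(g_k/\eps_k)$. Hence $p\cdot v$ is constant, and it vanishes because its mean is zero. Dividing \eqref{eq:Omega} by $\eps_k$ and using \eqref{eq:Gilbert}, we find in the limit
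$$(1+\lambda^2)\,p\times\Delta v=p\times(\lambda\,\del_tv+p\times\del_tv).$$
After identifying $p^\perp$ with $\C$, this reads $\del_tv=(\lambda-i)\Delta v$. Therefore $v$ is smooth and $|\nabla v|\le c$ in $P_{1/4}$.

Let $0<r\le\theta$. Cover $B_\theta$ by balls $B_r(x_j)$ such that the balls $B_{3r}(x_j)$ lie in $B_{4\theta}$ and have bounded overlap. By \eqref{eq:local}, Proposition \ref{prop:slice} applies to $u_k(t)$ on each of them for large $k$ and almost every $t\in(-\theta^2,0)$, with a number $\delta_k\to0$ independent of $t$ and $j$. We use it with the constant vector $p_k+\eps_kv(t,x_j)$. Summing over $j$, integrating in $t$ and using \eqref{eq:local} for the tension, we get
$$\limsup_{k\to\infty}\frac{\theta^n\E_{u_k}(0,\theta)}{\eps_k^2}\le c\sum_j\int_{-\theta^2}^0\int_{B_{3r}(x_j)}\frac{|v-v(t,x_j)|^2}{r^2}+c\,r^2\le c\,\theta^{n+2}+c\,r^2 .$$
Letting $r\to0$ gives $\theta^{3/2}\le c\,\theta^2$, which is false for small $\theta$.
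\end{proof}

\begin{proposition}\label{prop:eps}
There is $\eps_0=\eps_0(\lambda,n)\in(0,1)$ such that the following holds. Let $u_k$ be strong solutions in $P_r(z)$ with $\kappa_k\to0$ that converge in $L^2_{\rm loc}$ to a weak solution $\m$. If $0<\eps\le\eps_0$ and $\liminf_k\E_{u_k}(z,r)\le\eps^2$, then $\m$ is smooth in $P_{r/2}(z)$, and there
$$r^{j+2l}\,|\del_t^l\nabla^j\m|\le c_{j,l}\,\eps\quad\text{for }j+l\ge1 .$$
In particular, this holds for a strong solution $\m$ with $\kappa=0$ and $\E_{\m}(z,r)\le\eps^2$.
\end{proposition}

\begin{proof}
We may assume $P_r(z)=P_1$ and $\E_{u_k}(0,1)\le2\eps^2$. For $z'\in P_{3/4}$ we then have $\E_{u_k}(z',\frac14)\le2\cdot4^n\eps^2\le\eps_1^2$, provided $\eps_0$ is small. Lemma \ref{lem:decay} can be iterated as long as the radius exceeds $\kappa_k/\eps_1$. So for each $s\le\frac14$ and all large $k$ we have $\E_{u_k}(z',s)\le c\,\eps^2s^{3/2}$. By \eqref{eq:local} and lower semicontinuity, $\m$ satisfies the hypothesis of Lemma \ref{lem:Morrey} with $c\eps$ in place of $\eps$.
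\end{proof}

\subsection{Weak solutions with gradient in $L^n$}

\begin{lemma}\label{lem:strong}
Let $n\ge3$. A weak solution of finite energy with $\nabla\m\in L^\infty((0,T);L^n)$ is a strong solution.
\end{lemma}

\begin{proof}
By \eqref{eq:Gilbert} we have $\tau=\Delta\m+|\nabla\m|^2\m\in L^2_tL^2_x$, so it suffices to show $\nabla\m\in L^4_tL^4_x$. This is clear for $n\ge4$. Let $n=3$, and let $u=\m(t)$ be a slice with $\tau\in L^2$, $\nabla u\in L^2$ and $\|\nabla u\|_{L^3}\le M$. We claim that
$$\|\nabla u\|_{L^4}^4\le C(M)\big(1+\|\tau\|_{L^2}^2\big).$$
Since $\|\nabla u\|_{L^4}^4$ and $\|\tau\|_{L^2}^2$ scale in the same way, we may assume $\|\tau\|_{L^2}\le1$.

First we show $\nabla^2u\in L^2$. Write $|\nabla u|^2u=(b_1+b_2)\nabla u$, where $b_1$ is small in $L^3$ and $b_2$ is bounded. By the Hardy-Littlewood-Sobolev inequality, $Af=\nabla(-\Delta)^{-1}(b_1f)$ is a contraction on both $L^3$ and $L^6$. Moreover $(1-A)\nabla u=\nabla(-\Delta)^{-1}(b_2\nabla u-\tau)$ lies in $L^3\cap L^6$. The Neumann series gives $\nabla u\in L^3\cap L^6$, and hence $\Delta u\in L^2$.

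Let $\Theta(x,s)=s^{-1}\int_{B_s(x)}|\nabla u|^2$. By H\"older's inequality,
$$\Theta(x,2^k)\le c\sum_{j\le k}2^{j-k}\,\|\nabla u\|^2_{L^3(B_{2^j}(x)\setminus B_{2^{j-1}}(x))},$$
so that $\sum_{k\in\Z}\Theta(x,2^k)^{3/2}\le cM^3$. Given $\delta>0$, there is therefore $s_0=s_0(M,\delta)>0$ such that every $x$ admits a radius $r\in[s_0,\delta^2]$ with $\Theta(x,r)\le\delta^2$. Inequality \eqref{eq:Pohozaev} gives $\Theta(x,s)^{1/2}\le\Theta(x,r)^{1/2}+2r^{1/2}$ for $s\le r$. Thus $\Theta(x,s)\le9\delta^2$ for all $x$ and all $s\le s_0$.

By Poincar\'e's inequality on dyadic balls it follows that, for almost every $x$,
$$|\nabla u(x)|\le c_1\delta/s+c_1s\,\M(\nabla^2u)(x)\quad\text{for all }s\le s_0 .$$
Where $|\nabla u(x)|\ge2c_1\delta/s_0$, we choose $s=2c_1\delta/|\nabla u(x)|$ and find $|\nabla u|^2\le c\,\delta\,\M(\nabla^2u)$. Consequently
$$\|\nabla u\|_{L^4}^4\le c\,\delta^2\|\Delta u\|_{L^2}^2+\frac{c\,\delta M^3}{s_0}\le c\,\delta^2\big(1+\|\nabla u\|_{L^4}^4\big)+\frac{c\,\delta M^3}{s_0}.$$
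A small choice of $\delta$ proves the claim.
\end{proof}

\section{Estimates for solutions of small mean oscillation}\label{sec:BMO}

For a smooth solution $\m$ of LLG we consider the Carleson norm
$$K_{\m}(T)=\sup_{x\in\R^n,\ 0<r^2\le T}\Big(r^{-n}\int_0^{r^2}\!\!\int_{B_r(x)}|\nabla\m|^2\Big)^{1/2}.$$
If $K_{\m}(T)\le\eps_0$, then Proposition \ref{prop:eps} gives
\begin{equation}\label{eq:pointwise}
t^{l+j/2}\,\|\del_t^l\nabla^j\m(t)\|_{L^\infty}\le c_{j,l}\,K_{\m}(T)\quad\text{for }0<t\le T,\ j+l\ge1 .
\end{equation}

\subsection{The a priori estimate}

\begin{proposition}\label{prop:apriori}
There are constants $\rho_0,c_0>0$ with $c_0\rho_0\le\eps_0$ such that the following holds. Let $\m$ be a smooth solution in $[0,T]\times\R^n$ with bounded derivatives and with $\eps=[\m(0)]_{\BMO}\le\rho_0$. Let $h(t)=\exp(\lambda t\Delta)\m(0)$. Then
$$K_{\m}(T)\le c_0\,\eps,\qquad\sup_{t\le T}\,[\m(t)]_{\BMO}\le c\,\eps,$$
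and for $t\le\min\{1,T\}$
\begin{equation}\label{eq:trace}
\int|\m(t)-h(t)|^2\omega\le c\int_0^t\!\!\int|\nabla h|^2\omega .
\end{equation}
\end{proposition}

\begin{proof}
Assume first that $K=K_{\m}(T)\le K_0$, for a small constant $K_0\le\eps_0$ to be chosen. The difference $\Phi=\m-h$ vanishes at $t=0$ and solves
$$\del_t\Phi-\lambda\Delta\Phi=\lambda|\nabla\m|^2\m-\div(\m\times\nabla\m).$$
Duhamel's formula and \eqref{eq:pointwise} give
$$|\Phi(t,x)|\le\frac{c}{t^{n/2}}\int_0^{t/2}\!\!\int|\nabla\m|^2\omega_{x,\sqrt t}+cK^2\int_{t/2}^t\frac{ds}{s}+cK\int_0^t\frac{ds}{\sqrt{s(t-s)}}\le cK .$$
Now we test the equation with $\Phi\,\omega$. The decisive point is the identity
$$(\m\times\nabla\m):\nabla\Phi=(\m\times\nabla h):\nabla\Phi .$$
Since $|\nabla\omega|\le\omega$, we obtain
\begin{multline*}
\frac12\frac{d}{dt}\int|\Phi|^2\omega+\lambda\int|\nabla\Phi|^2\omega\\
\le\int\Big(|\nabla h||\nabla\Phi|+\big(\lambda|\nabla\Phi|+|\nabla\m|\big)|\Phi|+cK|\nabla\m|^2\Big)\omega .
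\end{multline*}
We insert $|\nabla\m|\le|\nabla\Phi|+|\nabla h|$. For small $K_0$, Young's inequality leads to
$$\frac{d}{dt}\int|\Phi|^2\omega+\lambda\int|\nabla\Phi|^2\omega\le c\int\big(|\Phi|^2+|\nabla h|^2\big)\omega ,$$
and \eqref{eq:trace} follows from Gronwall's lemma.

The Carleson measure characterization of $\BMO$ \cite[Chapter IV]{St} states that $\int_0^{r^2}\int_{B_r(x)}|\nabla h|^2\le c\,\eps^2r^n$ for all balls. If $T\ge1$, we therefore get $\int_0^1\int|\nabla\m|^2\omega\le c\,\eps^2$. Translating and rescaling, we conclude for arbitrary $T$ that $K\le c_0\eps$. Also $[\m(t)]_{\BMO}\le[h(t)]_{\BMO}+2\|\Phi\|_{L^\infty}\le c\,\eps$.

It remains to remove the assumption. Since $\nabla\m$ is bounded, $t\mapsto K_{\m}(t)$ is continuous and tends to zero as $t\searrow0$. We have shown that it takes no value in $(c_0\eps,K_0]$. If $c_0\rho_0<K_0$, it therefore never exceeds $c_0\eps$.
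\end{proof}

\subsection{Uniqueness and stability}

\begin{lemma}\label{lem:stability}
There is $K_1\in(0,\eps_0]$ such that the following holds. Let $\m_1,\m_2$ be smooth solutions in $(0,\infty)\times\R^n$ that attain their initial values in $L^2_{\rm loc}$ and satisfy $K_{\m_i}(\infty)\le K_1$. Then
$$\|(\m_1-\m_2)(t)\|_{L^p}\le c\,\|(\m_1-\m_2)(0)\|_{L^p}\quad\text{for }t>0,\ 3\le p\le\infty .$$
\end{lemma}

\begin{proof}
The difference $\Phi=\m_1-\m_2$ solves the linear strongly parabolic system
\begin{multline*}
\del_t\Phi=\div\big(\lambda\nabla\Phi-\m_2\times\nabla\Phi-\Phi\times\nabla\m_1\big)\\
+\lambda|\nabla\m_1|^2\Phi+\lambda\big(\nabla\Phi:\nabla(\m_1+\m_2)\big)\m_2 .
\end{multline*}
By \eqref{eq:pointwise}, the coefficients and all their derivatives obey universal bounds for $\frac14\le t\le1$. We use first the interior estimate for this system, and then the test function $\Phi\,\omega$ and Gronwall's lemma. For $|y|<1$ this gives
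$$|\Phi(1,y)|^2\le c\sup_{t\le1}\int|\Phi(t)|^2\omega\le c\int|\Phi(0)|^2\omega+c\sum_{i=1,2}\int_0^1\!\!\int|\nabla\m_i|^2|\Phi|^2\omega .$$

Let $\Phi^*(x)=\sup\{|\Phi(t,y)|:|y-x|<\sqrt t\}$. Carleson's inequality \cite[Chapter II]{St}, applied to the restriction of $\Phi$ to $(0,1)\times B_1(x)$, reads
$$\int_0^1\!\!\int_{B_1(x)}|\nabla\m_i|^2|\Phi|^2\le c\,K_1^2\int_{B_2(x)}(\Phi^*)^2 .$$
We multiply by $\omega(x)$ and integrate. Since $\int|f|\,\omega\le c\,\M f(0)$ for any $f$, translation and scaling give the pointwise inequality
$$(\Phi^*)^2\le c\,\M\big(|\Phi(0)|^2\big)+c\,K_1^2\,\M\big((\Phi^*)^2\big).$$
As $\Phi^*\le2$, iteration shows for small $K_1$ that
$$(\Phi^*)^2\le c\sum_{j\ge0}(cK_1^2)^j\,\M^{j+1}\big(|\Phi(0)|^2\big).$$
The norm of $\M$ on $L^{p/2}$ is bounded uniformly for $p\ge3$. After decreasing $K_1$, the claim follows.
\end{proof}

\section{Backward uniqueness for the complex Ginzburg-Landau operator}\label{sec:BU}

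In this section $\gamma=\lambda-i$ and $\LL=\del_t-\gamma\Delta$.

\subsection{A Carleman inequality}

\begin{lemma}\label{lem:Carleman}
Let $R>0$, and let $\Lambda$ be large in terms of $R$ and $n$. Let
$$\phi(t,x)=\Lambda|x|^{4/3}+\vartheta(t),\quad\text{where }\vartheta\in C^{1,1}([t_1,t_2])\text{ and }\vartheta''\ge-2\Lambda^3 .$$
Let $U:[t_1,t_2]\times\R^n\to\C$ be smooth, with Gaussian decay of $U$ and its derivatives. If $U$ vanishes for $t\in\{t_1,t_2\}$ and for $|x|\le R$, then
$$\Lambda^3\iint|e^\phi U|^2\le\iint|e^\phi\LL U|^2 .$$
\end{lemma}

\begin{proof}
Let $f=e^\phi U$, $H=\Delta+|\nabla\phi|^2$ and $D=-2\nabla\phi\cdot\nabla-\Delta\phi$. Then $e^\phi\LL U=Sf+Af$, where
$$S=-\vartheta'-\lambda H+iD\quad\text{and}\quad A=\del_t+iH-\lambda D$$
are symmetric and skew-symmetric, respectively. We have $[S,A]=\vartheta''+(1+\lambda^2)[H,D]$, and $\|Sf+Af\|_{L^2}^2\ge\langle[S,A]f,f\rangle$. Integration by parts gives
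$$\langle[H,D]f,f\rangle=\iint4\,\nabla^2\phi(\nabla f,\nabla\bar f)+\big(4\,\nabla^2\phi(\nabla\phi,\nabla\phi)-\Delta^2\phi\big)|f|^2 .$$
Here $\nabla^2\phi\ge0$ and $4\,\nabla^2\phi(\nabla\phi,\nabla\phi)=\frac{256}{81}\Lambda^3$, while $|\Delta^2\phi|\le c\Lambda R^{-8/3}$ on the support of $f$. Since $\frac{256}{81}>3$, the claim follows.
\end{proof}

\subsection{Uniqueness in exterior domains}

\begin{proposition}\label{prop:BU}
Let $R>0$. Let $w:[t_1,t_2]\times\{|x|\ge R\}\to\C$ be smooth and bounded together with all its derivatives, and assume $|\LL w|\le V|w|$ for a constant $V$. Then $w\equiv0$ in each of the following cases:
\begin{enumerate}
\item[(i)] $w$ vanishes for $|x|\ge R_1$, for some $R_1$;
\item[(ii)] $w$ vanishes for $t=t_2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Constants $C$ are independent of $\Lambda$.

(i) Let $I\subset(t_1,t_2)$ be a compact interval and $R'>R$. Choose a smooth function $\vartheta_0\le0$ that vanishes on $I$ and is below $-R_1^{4/3}$ near $t_1$ and $t_2$. Choose a cut-off function $\xi\in C_0^\infty((t_1,t_2))$ that equals $1$ where $\vartheta_0\ge-R_1^{4/3}$. Let $\chi(x)$ be a cut-off function that vanishes for $|x|\le R$ and equals $1$ for $|x|\ge R'$. Lemma \ref{lem:Carleman} with $\vartheta=\Lambda\vartheta_0$ gives, for large $\Lambda$,
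$$(\Lambda^3-3V^2)\iint|e^\phi\xi\chi w|^2\le C+C\exp\big(2\Lambda R'^{\,4/3}\big).$$
The two terms on the right come from the derivatives of $\xi$ and of $\chi$. Letting $\Lambda\to\infty$, we see that $w=0$ in $I\times\{|x|>R'\}$. Since $I$ and $R'$ are arbitrary, $w\equiv0$.

(ii) By translation and scaling we may assume $[t_1,t_2]=[-1,0]$. Let $b=\mathrm{Re}\,\frac1{4\gamma}>0$. By Young's inequality there is $N>4$, depending only on $\lambda$, such that
\begin{equation}\label{eq:N}
\Lambda|y|^{4/3}-(N/2-2)^2\Lambda^3\le b|y|^2/4\quad\text{for all }y\in\R^n,\ \Lambda>0 .
\end{equation}
For $1\le s\le N$ and $|y|\ge NR$ we consider the Appell transform
$$U(s,y)=s^{-n/2}\exp\Big(-\frac{|y|^2}{4\gamma s}\Big)\,w\Big(\frac1N-\frac1s,\frac ys\Big).$$
A direct computation shows that $(\del_s-\gamma\Delta)U$ is $s^{-2}$ times the same transform of $\LL w$. Hence $|(\del_s-\gamma\Delta)U|\le V|U|$. Moreover $U(N,\cdot)=0$ and $|U|\le C\exp(-b|y|^2/s)$, and all derivatives of $U$ have Gaussian decay.

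Let $\xi(s)$ vanish at $s=1$ and equal $1$ for $s\ge2$. Let $\chi(y)$ vanish for $|y|\le NR$ and equal $1$ for $|y|\ge2NR$. We apply Lemma \ref{lem:Carleman} to $\xi\chi U$ with $\vartheta(s)=-\Lambda^3(N/2-s)_+^2$. For $s\le2$, inequality \eqref{eq:N} gives $|e^\phi U|\le C\exp(-b|y|^2/4)$. Therefore
$$(\Lambda^3-3V^2)\iint|e^\phi\xi\chi U|^2\le C+C\exp\big(2\Lambda(2NR)^{4/3}\big).$$
Letting $\Lambda\to\infty$, we find $U=0$ for $s\ge N/2$ and $|y|>2NR$. Thus $w=0$ in $[-\frac1N,0]\times\{|x|>4R\}$, and by (i) in $[-\frac1N,0]\times\{|x|\ge R\}$. Since $N$ does not depend on $V$ or $R$, we can repeat the argument on $[-1,-\frac1N]$ and so on, which exhausts $(-1,0]$.
\end{proof}

\section{Proof of the Theorems}\label{sec:proofs}

\subsection{Initial data of small mean oscillation}
We prove Theorem \ref{thm:BMO}. Let $\eta=\min\{\rho_0,K_1/c_0\}$ and $\eps=[\m_0]_{\BMO}\le\rho$, where $\rho$ is small compared with $\eta$.

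We first approximate $\m_0$ by smooth periodic maps. Let $f_k$ be the extension of $\m_0|_{[-k,k]^n}$ by repeated even reflection in the faces of the cube. The reflections fold any cube of side at most $2k$ into a cube of the same size, in an at most $2^n$-to-one manner. Any larger cube is covered by copies of $[-k,k]^n$ of at most $3^n$ times its volume. Hence $[f_k]_{\BMO}\le c\eps$.

As in \cite{SU}, it follows that $1-|\varphi_{1/k}*f_k|\le c\eps\le\frac12$. So the maps
\begin{equation}\label{eq:approx}
\m_0^k=\frac{\varphi_{1/k}*f_k}{|\varphi_{1/k}*f_k|}
\end{equation}
are smooth and periodic, satisfy $[\m_0^k]_{\BMO}\le c\eps$, and converge to $\m_0$ in $L^2(\omega\,dx)$. By Proposition \ref{prop:apriori} and \eqref{eq:pointwise}, their classical solutions $\m^k$ are global. A subsequence converges in $C^\infty_{\rm loc}((0,\infty)\times\R^n)$ to a solution $\m$ that satisfies \eqref{eq:main}.

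By the weighted energy estimate for the heat equation, the caloric extensions satisfy $\int_0^1\int|\nabla h^k-\nabla h|^2\omega\to0$. Hence \eqref{eq:trace} passes to the limit and shows that $\m(t)\to\m_0$ in $L^2_{\rm loc}$.

Next let $\tilde\m$ be any smooth solution in the class \eqref{eq:class}. Proposition \ref{prop:eps}, applied on small cylinders, shows that all its derivatives are bounded on compact time intervals in $(0,\infty)$. We apply Proposition \ref{prop:apriori} from initial times $s_k\searrow0$ with $[\tilde\m(s_k)]_{\BMO}<\eta$, and obtain $K_{\tilde\m}(\infty)\le c_0\eta\le K_1$. Lemma \ref{lem:stability} now gives uniqueness and the $L^p$ estimate for differences. Comparing $\m$ with its spatial translates gives the $L^p$ estimate for the gradient.

Finally let $\m_0-\m_\infty\in H^1$. In this case we may take $f_k=\m_0$ in \eqref{eq:approx}. Then $\m_0^k-\m_\infty\in H^\infty$ and $E(\m_0^k)\to E(\m_0)$, so $E(\m(t))\le E(\m_0)$. Comparison with the constant solution shows that $\m(t)-\m_\infty$ is bounded in $L^3$. Since $\|\nabla\m(t)\|_{L^\infty}\to0$, we conclude that $\m(t)\to\m_\infty$ in $C^1(\R^n)$. \qed

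\subsection{Initial data in $\dot B^0_{\infty,q}$ for $q>2$}
We prove Theorem \ref{thm:sharp}. Suppose that a classical solution with $\m_\infty=\ez$ is global. Then $\E_{\m}((t,x),\sqrt t)\le2E(\m_0)\,t^{1-n/2}$, so $\|\nabla\m(t)\|_{L^\infty}\to0$ by Proposition \ref{prop:eps}. By Sobolev's inequality $\m(t)-\ez$ is bounded in $L^{2n/(n-2)}$, and hence it tends to zero uniformly. Thus $\m_0$ is null-homotopic as a map on $\R^n\cup\{\infty\}=\mathbb S^n$. It therefore suffices to construct homotopically nontrivial maps of small norm.

It is known that $\pi_n(\St)\ne0$ for all $n\ge2$, see \cite{IMW}. For $n\ge3$ the circle bundle $SO(3)\to\St$ induces an isomorphism on $\pi_n$. So there is a smooth map $\mathcal R:\R^n\to SO(3)$, equal to the identity outside $B_1$, such that $\mathcal R\ez$ is not null-homotopic.

Define $\iota:\C\to\R^3$ by $\iota(a+ib)=a\,\ez+b\,\mathbf e_1$, and consider the real-valued function
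$$J(\alpha)=\frac1{2\pi}\int_0^{2\pi}\exp(i\alpha\cos\sigma)\,d\sigma=1-\frac{\alpha^2}4+O(\alpha^4).$$
For small $\delta>0$ let $k=\lceil\delta^{-2}|\log\delta|\rceil$. Since $q>2$,
\begin{equation}\label{eq:delta}
J(\delta)^k\to0\quad\text{and}\quad\delta\,k^{1/q}\to0\quad\text{as }\delta\to0 .
\end{equation}
Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. With large numbers $L$ and $N_1,\dots,N_k$ to be chosen in this order, we set $\alpha(x)=\delta\,\chi(L^{-1}\log_2|x|)$ and
$$Y_j=J(\alpha)^{k-j}\exp\Big(i\alpha\sum_{l=1}^j\cos(N_lx_1)\Big),\qquad\m_0=\mathcal R\,\iota(Y_k).$$
The map $\m_0$ is smooth, $\St$-valued and equal to $\ez$ outside a compact set. Shrinking the phase to zero deforms it into $\mathcal R\ez$, so it is not null-homotopic. With $f=J(\alpha)^k-1$ and $D_j=\mathcal R\,\iota(Y_j-Y_{j-1})$ we have
$$\m_0-\ez=J(\delta)^k(\mathcal R\ez-\ez)+f\,\ez+\sum_{j=1}^kD_j .$$

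The norm of the first term is small by \eqref{eq:delta}. For the second, $\nabla f$ is supported in $2^L\le|x|\le2^{2L}$ and bounded by $C_\delta/(L|x|)$. Hence
$$\|\dot\Delta_\ell f\|_{L^\infty}\le C_\delta L^{-1}\min\big\{1,\,2^{-\ell-L},\,2^{(n-1)(\ell+2L)}\big\}.$$
So $\|f\|_{\dot B^0_{\infty,q}}\le C_\delta L^{1/q-1}$, which is at most $\delta$ for large $L$.

For the remaining terms we write $D_j(x)=A_j(x,N_jx_1)$, where
$$A_j(x,\sigma)=\mathcal R\,\iota\Big(\frac{Y_{j-1}}{J(\alpha)}\big(\exp(i\alpha\cos\sigma)-J(\alpha)\big)\Big).$$
This function is smooth, compactly supported in $x$ and independent of $N_j$. It is periodic with mean zero in $\sigma$, and $|A_j|+|\del_\sigma A_j|\le c\delta$. For large $N_j$ we thus have $|\nabla D_j|\le c\delta N_j$, and so
$$\|\dot\Delta_\ell D_j\|_{L^\infty}\le c\,\delta N_j2^{-\ell}.$$
Let $B_j(x,\sigma)=\int_0^\sigma A_j(x,\sigma')\,d\sigma'$. Then $|B_j|\le c\delta$ and
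$$N_jD_j=\del_1\big[B_j(x,N_jx_1)\big]-(\del_{x_1}B_j)(x,N_jx_1).$$
With $C_j$ independent of $N_j$, this gives
$$\|\dot\Delta_\ell D_j\|_{L^\infty}\le c\,\delta\,2^\ell N_j^{-1}+C_jN_j^{-1}\min\{1,2^{n\ell}\}.$$
We choose $N_j\ge2N_{j-1}$ so large that the sum of the last term over all $\ell$ with $2^\ell\le N_j$ is at most $\delta/k$. The sequence $\ell\mapsto\sum_j\min\{2^\ell/N_j,N_j/2^\ell\}$ is bounded by $c$, and its sum is at most $ck$. Therefore
$$\Big\|\sum_jD_j\Big\|_{\dot B^0_{\infty,q}}\le c\,\delta\,k^{1/q}+\delta .$$
By \eqref{eq:delta}, the norm of $\m_0-\ez$ is less than $\eps$ for small $\delta$. \qed

\subsection{Gradients bounded in $L^n$}
Theorem \ref{thm:Ln} will follow from the next statement.

\begin{proposition}\label{prop:blowup}
Let $n\ge3$, and let $\m$ be a strong solution with $\kappa=0$ and finite energy in $(0,T)\times\R^n$. Assume $\|\nabla\m(t_k)\|_{L^n}\le M$ for a sequence $t_k\nearrow T$. Then every $x_0\in\R^n$ admits a radius $r\le\sqrt T$ with $\E_{\m}((T,x_0),r)<\eps_0^2$.
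\end{proposition}

\begin{proof}
Suppose this fails at $x_0$. Let $r_k=\sqrt{T-t_k}$ and $\m_k(t,x)=\m(T+r_k^2t,x_0+r_kx)$. Then
\begin{equation}\label{eq:concentration}
\E_{\m_k}(0,r)\ge\eps_0^2\quad\text{for all }k\text{ and }0<r\le1 .
\end{equation}

\emph{Step 1: The limit.} Since $\|\nabla\m_k(-1)\|_{L^n}\le M$, estimate \eqref{eq:forward} gives, for all $x$,
\begin{equation}\label{eq:uloc}
\sup_{-1<t<0}\int_{B_1(x)}|\nabla\m_k(t)|^2+\int_{-1}^0\int_{B_1(x)}|\del_t\m_k|^2\le cM^2 .
\end{equation}
Along a subsequence, $\m_k\to v$ in $C^0([-1,0];L^2_{\rm loc})$ and $|\nabla\m_k(-1)|^2\rightharpoonup f$ in $L^{n/2}$. By lower semicontinuity $\nabla\m(T)\in L^n$, so $\nabla\m_k(0)\to0$ in $L^n_{\rm loc}$. Thus $v(0)$ is constant, and after a rotation $v(0)=\ez$.

\emph{Step 2: Regularity at early times and far away.} For $0<r\le1$, estimate \eqref{eq:forward} yields
$$\limsup_{k\to\infty}\E_{\m_k}\big((r^2-1,x),r\big)\le c\,\beta(x,r),\quad\text{where}\quad\beta(x,r)=r^{2-n}\int f\,\omega_{x,r}.$$
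By H\"older's inequality $\beta\le c\|f\|_{L^{n/2}}$. Approximating $f$ by bounded functions with compact support, we see that
$$\lim_{r\to0}\,\sup_x\beta(x,r)=0\quad\text{and}\quad\lim_{|x|\to\infty}\,\sup_{r\le1}\beta(x,r)=0 .$$
We apply Proposition \ref{prop:eps} to $\m_k$ in these cylinders. By the first limit there are times $-1<s_1<s_2<0$ such that $\m_k\to v$ in $C^\infty_{\rm loc}([s_1,s_2]\times\R^n)$. By the second, there is $R$ such that $v$ is a smooth solution in $[s_1,0]\times\{|x|\ge R\}$, with bounded derivatives and $|\del_tv|\le\frac12$. In particular $|v-\ez|\le\frac12$ in this region.

\emph{Step 3: The limit is constant at time $s_2$.} Wherever $v$ is a smooth solution with $|v-\ez|\le\frac12$, the stereographic coordinate $w=(v_1+iv_2)/(1+v_3)$ satisfies
$$\LL w=-\frac{2\gamma\,\bar w}{1+|w|^2}\sum_j(\del_jw)^2,\quad\text{hence}\quad|\LL w|\le2|\gamma|\,|\nabla w|^2|w| .$$
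Proposition \ref{prop:BU}(ii) shows that $v=\ez$ in $[s_1,0]\times\{|x|\ge R\}$.

Let $R_*\ge0$ be the least radius such that $v=\ez$ in $[s_1,s_2]\times\{|x|\ge R_*\}$. If $R_*>0$, then by continuity $|v-\ez|\le\frac12$ in $[s_1,s_2]\times\{|x|\ge R'\}$ for some $0<R'<R_*$. Proposition \ref{prop:BU}(i) then contradicts the minimality of $R_*$. Hence $v(s_2)\equiv\ez$.

It follows that $\nabla\m_k(s_2)\to0$ locally uniformly. Let $r=\sqrt{-s_2}$. In view of \eqref{eq:uloc} we have $\int|\nabla\m_k(s_2)|^2\omega_{0,r}\to0$. Then \eqref{eq:forward} gives $\E_{\m_k}(0,r)\to0$, contrary to \eqref{eq:concentration}.
\end{proof}

In case (a) of Theorem \ref{thm:Ln}, the solution is strong by Lemma \ref{lem:strong}. Proposition \ref{prop:blowup} therefore applies with any $t_0\in(0,T]$ in place of $T$. If $t_0<T$, the strict inequality persists when the cylinder is shifted slightly forward in time. By Proposition \ref{prop:eps}, $\m$ is smooth in $(0,T]\times\R^n$.

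In case (b), Propositions \ref{prop:blowup} and \ref{prop:eps} bound all derivatives near each point $(T,x_0)$. The bounds are uniform for large $|x_0|$, because $\E_{\m}((T,x_0),\sqrt T)\to0$ as $|x_0|\to\infty$. A finite covering of the remaining compact set finishes the proof. \qed

\subsection{Initial data of finite energy}
We prove Theorem \ref{thm:partial}. Following Alouges and Soyeur \cite{AS}, we solve \eqref{eq:Gilbert} with $\kappa=1/k$ in $(0,\infty)\times B_k$, with Neumann conditions and initial value $\m_0$. Their Galerkin scheme works in any dimension when it is set up in $H^1\cap L^4(B_k)$. Indeed, the matrix $\lambda+u\,\times$ is coercive, and testing with $\del_tu$ gives the energy identity. In the limit we obtain a solution $u_k$ with
\begin{equation}\label{eq:GLenergy}
\frac12\int_{B_k}e_\kappa(t)+\frac{\lambda}{1+\lambda^2}\int_0^t\!\!\int_{B_k}|\del_tu_k|^2\le E_0 .
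\end{equation}
Testing with $(1-1/|u_k|)_+u_k$ shows that $\int(|u_k|-1)_+^2$ is nonincreasing, so $|u_k|\le1$. The equation then gives $\Delta u_k\in L^2_{\rm loc}$, and $u_k$ is a strong solution.

By \eqref{eq:GLenergy}, a subsequence converges in $C^0_{\rm loc}([0,\infty);L^2_{\rm loc})$ to an $\St$-valued map $\m$ of finite energy, with $\m(0)=\m_0$ and $E(\m(t))\le E_0$. Passing to the limit in \eqref{eq:Omega} and \eqref{eq:Gilbert} gives
$$(1+\lambda^2)\div(\m\times\nabla\m)=\m\times(\lambda\,\del_t\m+\m\times\del_t\m).$$
Testing this with $\m\times\Phi$ yields \eqref{eq:Gilbert} with $\kappa=0$. So $\m$ is a weak solution.

Let $\Sigma$ be the complement of the largest open set on which $\m$ is smooth. Since $\E_{u_k}((t,x),\sqrt t)\le2E_0t^{1-n/2}$, Proposition \ref{prop:eps} shows that $\Sigma\subset\{t\le T_0\}$ with $T_0=cE_0^{2/(n-2)}$.

Let $z=(t,x)\in\Sigma$ and $r^2\le t$, and set $Q_r(z)=(t-r^2,t+r^2)\times B_r(x)$. With $z'=(t+r^2/8,x)$ we have $z\in P_{r/2}(z')$ and $P_r(z')\subset Q_r(z)$. Hence Proposition \ref{prop:eps} implies
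$$\liminf_{k\to\infty}\int_{Q_r(z)}e_{1/k}(u_k)\ge\eps_0^2\,r^n .$$
By \eqref{eq:GLenergy} and Fatou's lemma, any disjoint family of such cylinders $Q_{r_j}(z_j)$ satisfies $\sum_jr_j^n\le c\,T_0E_0$. Vitali's covering lemma now bounds the parabolic Hausdorff measure of $\Sigma$. If all centres lie in one time slice and all radii equal $r$, the same argument bounds the number of cylinders by $cE_0r^{2-n}$. Hence $\mathcal H^{n-2}(\Sigma_t)\le cE_0$. \qed

\begin{thebibliography}{99}

\bibitem{AS} F. Alouges and A. Soyeur, On global weak solutions for Landau-Lifshitz equations: existence and nonuniqueness, \emph{Nonlinear Anal.} 18 (1992), 1071--1084.

\bibitem{BP} J. Bourgain and N. Pavlovi\'c, Ill-posedness of the Navier-Stokes equations in a critical space in 3D, \emph{J. Funct. Anal.} 255 (2008), 2233--2247.

\bibitem{Br} K. A. Brakke, \emph{The Motion of a Surface by its Mean Curvature}, Princeton University Press, 1978.

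\bibitem{CWY} S.-Y. A. Chang, L. Wang and P. C. Yang, Regularity of harmonic maps, \emph{Comm. Pure Appl. Math.} 52 (1999), 1099--1111.

\bibitem{Ch} S. Chanillo, Sobolev inequalities involving divergence free maps, \emph{Comm. Partial Differential Equations} 16 (1991), 1969--1994.

\bibitem{CD} Y. Chen and W.-Y. Ding, Blow-up and global existence for heat flows of harmonic maps, \emph{Invent. Math.} 99 (1990), 567--578.

\bibitem{CS} Y. Chen and M. Struwe, Existence and partial regularity results for the heat flow for harmonic maps, \emph{Math. Z.} 201 (1989), 83--103.

\bibitem{DW07} S. Ding and C. Wang, Finite time singularity of the Landau-Lifshitz-Gilbert equation, \emph{Int. Math. Res. Not.} (2007), rnm012.

\bibitem{DW01} W. Ding and Y. Wang, Local Schr\"odinger flow into K\"ahler manifolds, \emph{Sci. China Ser. A} 44 (2001), 1446--1464.

\bibitem{EKPV} L. Escauriaza, C. E. Kenig, G. Ponce and L. Vega, Hardy's uncertainty principle, convexity and Schr\"odinger evolutions, \emph{J. Eur. Math. Soc.} 10 (2008), 883--907.

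\bibitem{ESS} L. Escauriaza, G. Seregin and V. \v Sver\'ak, $L_{3,\infty}$-solutions of the Navier-Stokes equations and backward uniqueness, \emph{Russian Math. Surveys} 58 (2003), 211--250.

\bibitem{Ev} L. C. Evans, Partial regularity for stationary harmonic maps into spheres, \emph{Arch. Rational Mech. Anal.} 116 (1991), 101--113.

\bibitem{GS} M. Giaquinta and M. Struwe, On the partial regularity of weak solutions of nonlinear parabolic systems, \emph{Math. Z.} 179 (1982), 437--451.

\bibitem{GL} S. Guti\'errez and A. de Laire, The Cauchy problem for the Landau-Lifshitz-Gilbert equation in BMO and self-similar solutions, \emph{Nonlinearity} 32 (2019), 2522--2563.

\bibitem{He} L. I. Hedberg, On certain convolution inequalities, \emph{Proc. Amer. Math. Soc.} 36 (1972), 505--510.

\bibitem{IMW} S. O. Ivanov, R. Mikhailov and J. Wu, On nontriviality of certain homotopy groups of spheres, \emph{Homology Homotopy Appl.} 18 (2016), 337--344.

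\bibitem{KL} H. Koch and T. Lamm, Geometric flows with rough initial data, \emph{Asian J. Math.} 16 (2012), 209--235.

\bibitem{KT} H. Koch and D. Tataru, Well-posedness for the Navier-Stokes equations, \emph{Adv. Math.} 157 (2001), 22--35.

\bibitem{LLW} J. Lin, B. Lai and C. Wang, Global well-posedness of the Landau-Lifshitz-Gilbert equation for initial data in Morrey spaces, \emph{Calc. Var. Partial Differential Equations} 54 (2015), 665--692.

\bibitem{Liu} X. Liu, Partial regularity for the Landau-Lifshitz system, \emph{Calc. Var. Partial Differential Equations} 20 (2004), 153--173.

\bibitem{M05} C. Melcher, Existence of partially regular solutions for Landau-Lifshitz equations in $\R^3$, \emph{Comm. Partial Differential Equations} 30 (2005), 567--587.

\bibitem{M12} C. Melcher, Global solvability of the Cauchy problem for the Landau-Lifshitz-Gilbert equation in higher dimensions, \emph{Indiana Univ. Math. J.} 61 (2012), 1175--1200; arXiv:1105.1597.

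\bibitem{Me} V. Z. Meshkov, On the possible rate of decay at infinity of solutions of second order partial differential equations, \emph{Math. USSR-Sb.} 72 (1992), 343--361.

\bibitem{Mo} R. Moser, \emph{Partial Regularity for Harmonic Maps and Related Problems}, World Scientific, 2005.

\bibitem{Sch} W. Schlag, Schauder and $L^p$ estimates for parabolic systems via Campanato spaces, \emph{Comm. Partial Differential Equations} 21 (1996), 1141--1175.

\bibitem{SU} R. Schoen and K. Uhlenbeck, Boundary regularity and the Dirichlet problem for harmonic maps, \emph{J. Differential Geom.} 18 (1983), 253--268.

\bibitem{Se} G. Seregin, A certain necessary condition of potential blow up for Navier-Stokes equations, \emph{Comm. Math. Phys.} 312 (2012), 833--845.

\bibitem{St} E. M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.

\bibitem{Ta} M. E. Taylor, \emph{Partial Differential Equations III}, Springer, 1996.

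\bibitem{W06} C. Wang, On Landau-Lifshitz equation in dimensions at most four, \emph{Indiana Univ. Math. J.} 55 (2006), 1615--1644.

\bibitem{W08} C. Wang, Heat flow of harmonic maps whose gradients belong to $L^n_xL^\infty_t$, \emph{Arch. Ration. Mech. Anal.} 188 (2008), 351--369.

\bibitem{W11} C. Wang, Well-posedness for the heat flow of harmonic maps and the liquid crystal flow with rough initial data, \emph{Arch. Ration. Mech. Anal.} 200 (2011), 1--19.

\bibitem{Yo} T. Yoneda, Ill-posedness of the 3D-Navier-Stokes equations in a generalized Besov space near $\BMO^{-1}$, \emph{J. Funct. Anal.} 258 (2010), 3376--3387.

\end{thebibliography}

\end{document}
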